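\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks]{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\renewcommand{\P}{\mathbb P}
\newcommand{\diff}{\mathrm d}
\newcommand{\del}{\partial}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vol}{\mathrm{vol}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Anti-self-dual Einstein fillings via symplectic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a conformally compact anti-self-dual Einstein four-manifold with boundary $S^3$ is homeomorphic to the ball, and that no such manifold has boundary $\RP^3$. No symmetry is assumed, and the conformal class on the boundary is arbitrary. Both statements hold for every compact four-manifold with two-convex boundary whose curvature satisfies $R_{1212}+R_{1234}<0$, and both have versions for connected sums with $S^1\times S^2$. The proofs use the quantum cohomology of a symplectic compactification of the twistor space.
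\end{abstract}

\maketitle

\section{Introduction}

The twistor space of an anti-self-dual Einstein four-manifold with non-zero scalar curvature carries two geometries. One is complex, and is well suited to finding local solutions. Fine \cite{fine} uses it to parametrise the toric germs by an odd holomorphic function, giving a second form of the classification of Calderbank--Pedersen \cite{cp}. The other is symplectic. Here we use the symplectic geometry to control the global topology, when the scalar curvature is negative and there is no symmetry at all.

For positive scalar curvature the only complete examples are $S^4$ and $\overline{\P^2}$ \cite{fk,hitchin}. For negative scalar curvature there are many, and the basic class consists of the \emph{conformally compact} ones. These live on the interior of a compact manifold $M$, and $r^2g$ extends to a metric on $M$, where $r$ is a defining function for $\del M$. LeBrun \cite{lebrun1} showed that every real-analytic conformal structure on an oriented three-manifold is the conformal infinity of an anti-self-dual Einstein metric on a collar. This leaves two global questions. Which three-manifolds bound a complete metric, and what can the filling be?

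Let $M$ be a connected conformally compact anti-self-dual Einstein four-manifold and let $Y$ be a component of $\del M$. Our main result (Theorem \ref{main} and Corollary \ref{PE}) says:
\begin{itemize}
\item If $Y$ is diffeomorphic to $S^3$, then $M$ is homeomorphic to $B^4$.
\item If $Y$ is diffeomorphic to $\#^k(S^1\times S^2)$, then $Y=\del M$, the map $\pi_1(Y)\to\pi_1(M)$ is an isomorphism and $H_2(M;\Z)=H_3(M;\Z)=0$.
\item $Y$ is not diffeomorphic to $\RP^3\,\#^k(S^1\times S^2)$ for any $k\geq0$.
\end{itemize}
To our knowledge, the last statement gives the first oriented three-manifolds which are known not to bound such a metric in any conformal class.

In fact the equations are used only through the inequality
\begin{equation}\label{ineq}
R_{1212}+R_{1234}<0\quad\text{in every oriented orthonormal frame},
\end{equation}
where $R_{1212}$ is the sectional curvature. The asymptotics are used only through the two-convexity of large hypersurfaces. The first statement is thus a relative of the Cartan--Hadamard theorem in which only the curvature of $\Lambda^+$ is constrained. It does not follow from that theorem, since \eqref{ineq} permits positive sectional curvature and even totally geodesic two-spheres.

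Much of the earlier work on these metrics concerns existence. The ball carries an infinite-dimensional family \cite{lebrun2,biquard}. There are examples on $\mathcal O(-n)\to\P^1$ for $n\geq3$ \cite{pedersen}, on resolutions of cyclic singularities with $c_1<0$ \cite{cs}, and on disc bundles over surfaces of higher genus \cite{liliu}. In the other direction, a closed minimal surface satisfies an adjunction inequality \cite{fp} (see also \cite{cs}). This restricts the surfaces inside a filling, but says nothing directly about the boundary. For general conformally compact Einstein metrics, the boundary is connected if one component has non-negative Yamabe invariant \cite{wy,cg}, and the filling is a ball under positivity and renormalised volume hypotheses \cite{cqy}. Those results depend on the conformal class, whereas ours depend only on the diffeomorphism type of $Y$.

The symplectic form is due to Reznikov \cite{reznikov} and was studied in depth by Fine--Panov \cite{fp}. The relevant facts are recalled in \S\ref{review}. In \S\ref{cap} we compactify the twistor space by adding a quadric surface, and in \S\ref{curves} we count the spheres which meet it. Capping a filling and sweeping it out by spheres is the method of Gromov, Eliashberg, Floer and McDuff \cite{gromov,mcduff}. Their theorems on fillings of spheres do not apply here, because the boundary is a unit tangent bundle and the filling contains holomorphic spheres. What replaces asphericity is the fact that the two rulings of the quadric differ by the class of a twistor line.

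\section{Review of the symplectic twistor space}\label{review}

\subsection{Definite connections}

Let $E$ be an oriented Euclidean bundle of rank three over a connected oriented four-manifold $M$. We identify $\mathfrak{so}(E)$ with $E$ by the cross product. A metric connection is then given locally by one-forms $A_1,A_2,A_3$, and its curvature $F$ has components $F_1=\diff A_1+A_2\wedge A_3$ and cyclic permutations. For $E$-valued one-forms, $a\times b$ denotes the $E$-valued two-form with first component $a_2\wedge b_3-a_3\wedge b_2$.

Let $Z$ be the unit sphere bundle of $E$. Its fibres are the \emph{twistor lines}. The connection splits $TZ=H\oplus V$ into horizontal and vertical parts and induces a connection on $V$, whose curvature is a closed two-form $\omega$. At $u\in Z$,
$$
\omega=\langle F,u\rangle-(\text{area form of the fibre}).
$$
Adding $a\in\Omega^1(M;E)$ to the connection adds $\diff\langle a,u\rangle$ to $\omega$.

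The connection is called \emph{definite} \cite{fp} if $\langle F,u\rangle\wedge\langle F,u\rangle>0$ for all $u\neq0$. In this case $\omega$ is symplectic, and so are the twistor lines. The forms $\langle F,u\rangle$ are the self-dual forms of a unique conformal structure, so $E\cong\Lambda^+$. This has two consequences.
\begin{itemize}
\item[(Z1)] $c_1(Z)$ is either $0$ or $2c_1(V)$. Indeed, the canonical bundle of $H$ at $u$ is the orthogonal complement of $\langle F,u\rangle$ in $\Lambda^+$. This is isomorphic to $V$ as a real bundle, so $c_1(H)=\pm c_1(V)$.
\item[(Z2)] Some class in $H^2(Z;\Z)$ has degree one on the twistor lines. Indeed, $M$ is spin$^c$, so $Z$ is the projectivisation of a complex vector bundle of rank two.
\end{itemize}

\subsection{The curvature inequality}

Now let $M$ be Riemannian and take $E=\Lambda^+$ with the Levi-Civita connection. For an oriented orthonormal frame $f_1,\dots,f_4$, we give $u=f_1\wedge f_2+f_3\wedge f_4$ length one and write $J_u$ for the corresponding complex structure.

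If $Y$ is a hypersurface with unit normal $\nu$, oriented so that $\nu$ comes first, then $v\mapsto\nu\wedge v+*_Yv$ is an isometry $e\colon TY\to E$. We orient $E$ so that $e$ preserves orientation. Differentiating $e(v)$ shows that
\begin{equation}\label{gauss}
A|_Y=\Gamma+S,
\end{equation}
where $\Gamma$ is the Levi-Civita connection of $Y$ and $S=\nabla\nu$ is the shape operator, regarded as an $E$-valued one-form. With the same conventions,
\begin{equation}\label{tame}
\langle F,u\rangle(f_1,f_2)=-(R_{1212}+R_{1234}).
\end{equation}
So \eqref{ineq} says that $\langle F,u\rangle$ is positive on every $J_u$-complex line. In particular, it implies that the connection is definite. For an Einstein metric with $\Ric=-3g$, the inequality \eqref{ineq} holds exactly when every eigenvalue of $W^+$ is less than $1$.

We call $\del M$ \emph{two-convex} if the sum of any two principal curvatures is non-negative. Here $\nu$ points outwards, so a Euclidean ball qualifies.

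\subsection{Counting spheres}\label{GW}

Let $(X,\omega)$ be a closed symplectic six-manifold. It is automatically semipositive, so its genus zero Gromov--Witten invariants are defined by counting spheres for generic data \cite{rt,ms}. They are unchanged by small perturbations of $\omega$. We may therefore assume that $\omega$ is injective on $\mathcal H=H_2(X;\Z)/\text{torsion}$.

Let $\Lambda$ be the set of series $f=\sum_{\beta\in\mathcal H}c_\beta q^\beta$ with $c_\beta\in\Q$ and with finitely many non-zero terms below any given area. This is a field. It has the non-archimedean absolute value $|f|=\exp(-\omega(\beta))$, where $\beta$ is the exponent of least area which occurs in $f$. Two non-zero series have the same absolute value if and only if they have the same leading exponent.

Write $(\cdot,\cdot)$ for the Poincar\'e pairing, extended $\Lambda$-bilinearly. We use the following facts from \cite[Chapters 6, 7 and 11]{ms}.
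\begin{itemize}
\item[(Q1)] The invariant $\langle e_1,e_2,e_3\rangle_\beta$ vanishes unless the degrees of the $e_i$ add up to $6+2c_1(\beta)$. For $\beta=0$ it is the triple cup product. For $\beta\neq0$ it vanishes unless $\omega(\beta)>0$.
\item[(Q2)] The formula $(e_1*e_2,e_3)=\sum_\beta\langle e_1,e_2,e_3\rangle_\beta\,q^\beta$ defines a commutative and associative product on $H^{\mathrm{even}}(X;\Lambda)$, with unit $1$.
\item[(Q3)] If $c_1(\beta)>0$ and $\eta\in H^2(X;\Q)$, then $\langle\eta,e_1,\dots\rangle_\beta=(\eta\cdot\beta)\langle e_1,\dots\rangle_\beta$.
\item[(Q4)] Let $J$ be any tame almost complex structure and represent the $e_i$ by submanifolds. If no stable $J$-holomorphic map of genus zero and class $\beta$ meets them all, then the invariant is zero. Suppose instead that every such stable map is an embedded sphere, cut out transversally, near which $J$ is integrable and the submanifolds are complex. Then the invariant is the number of these spheres.
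\end{itemize}
The last item follows from the definition by Gromov compactness and the implicit function theorem.

\section{From a convex boundary to a divisor}\label{cap}

\subsection{Extending the connection to infinity}

Let $M$ be compact, with boundary defining function $r$, and let $E$ be defined over all of $M$. We say that a connection over the interior has a \emph{pole} at the boundary if it has the form
$$
A^\circ+e/r
$$
there, where the connection $A^\circ$ and the $E$-valued one-form $e$ are smooth up to the boundary, and $e$ restricts to an orientation-preserving isomorphism $T\del M\to E$. (Gauge theorists call this a Nahm pole.) The condition is local and does not depend on $r$. We call $M$ \emph{admissible} if it carries a definite connection with a pole at the boundary.

\begin{lemma}\label{extend}
A compact oriented Riemannian four-manifold which satisfies \eqref{ineq} and has two-convex boundary is admissible.
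\end{lemma}

\begin{proof}
On a collar of $\del M$, with outward coordinate $t\leq0$, write the connection on $\Lambda^+$ as a path $A_t$ of connections over $\del M$. For any such path the curvature is $\diff t\wedge\dot A_t+F_{A_t}$. So definiteness means that
\begin{equation}\label{path}
\langle\dot A_t,u\rangle\wedge\langle F_{A_t},u\rangle>0\quad\text{on }\del M,\text{ for all unit }u.
\end{equation}
Continue the path to $t\geq0$ by $A_t=A_0+te$, with $e$ as in \eqref{gauss}. Since $\Gamma$ is torsion-free,
$$
F_{A_t}=F_{A_0}+t\,S\times e+\tfrac12t^2\,e\times e.
$$
Identify $u$ with a unit tangent vector to $\del M$. The left side of \eqref{path} is then
$$
\Big(\langle F_{A_0},u\rangle(u^\perp)+t\tr(S|_{u^\perp})+t^2\Big)\vol.
$$
The first term is positive by \eqref{tame}, because the oriented plane $u^\perp\subset T\del M$ is a $J_u$-complex line. The second is non-negative by two-convexity. So \eqref{path} holds on both sides of $t=0$.

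The condition \eqref{path} is open, and it is convex in $\dot A_t$. It therefore survives smoothing the corner at $t=0$ on a short interval. Finally put $r=1/t$ for large $t$ and add the boundary $r=0$. The resulting manifold is diffeomorphic to $M$.
\end{proof}

The advantage of connections over metrics is that the data at infinity can be changed at will.

\begin{lemma}\label{standard}
Let $Y$ be a boundary component of an admissible manifold and let $h$ be any metric on $Y$. The connection can be altered in a collar of $Y$, remaining definite, so that near $Y$ it is
$$
\Gamma_h+e_h/r.
$$
Here $e_h\colon(TY,h)\to E$ is an oriented isometry and $\Gamma_h$ is the Levi-Civita connection of $h$, both pulled back to the collar.
\end{lemma}

\begin{proof}
By polar decomposition, $e|_{TY}$ is homotopic through isomorphisms to an isometry $e_h$. So there is a smooth path of pairs $(A^\circ_s,e_s)$ on the collar, $0\leq s\leq1$, from $(A^\circ,e)$ to $(\Gamma_h,e_h)$, in which each $e_s$ is an isomorphism on $TY$.

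Given $\delta>0$, choose a function $s(r)$ which is $0$ for $r\geq\delta$ and $1$ near $r=0$, with $|rs'(r)|\leq\delta$. For $r\leq\delta$, the curvature of $A^\circ_{s(r)}+e_{s(r)}/r$ satisfies
$$
r^2F=-\diff r\wedge e_s+\tfrac12e_s\times e_s+O(\delta),
$$
measured in a metric which is smooth up to the boundary. The component of the main term along a unit vector $u$ has square $-2\,\diff r\wedge e_{s,1}\wedge e_{s,2}\wedge e_{s,3}$. This is positive, uniformly in $s$. So the connection is definite when $\delta$ is small.
\end{proof}

\subsection{Removing copies of $S^1\times S^2$}

The next lemma reduces all the boundaries under consideration to $S^3$ and $\RP^3$. The model used in the proof is a variant of the rotationally symmetric connections in \cite{fp}.

\begin{lemma}\label{handle}
Let $M$ be admissible and let $K\subset\del M$ be a knot. For some framing of $K$, attaching a two-handle along $K$ gives an admissible manifold. The connection is changed only in a collar of the component containing $K$.
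\end{lemma}

\begin{proof}
Apply Lemma \ref{standard} with a metric which is the flat product $\diff s^2+|\diff z|^2$ on a neighbourhood $S^1\times D^2$ of $K$. By \eqref{gauss}, the connection near $K$ is then the connection on $\Lambda^+$ of the hyperbolic metric $r^{-2}(\diff r^2+\diff s^2+|\diff z|^2)$. Put $r=R/\cosh\rho$ and $z=R\tanh\rho\,e^{i\theta}$. The metric becomes
$$
\diff\rho^2+\sinh^2\!\rho\,\diff\theta^2+\cosh^2\!\rho\;g_\Sigma,\qquad g_\Sigma=R^{-2}(\diff R^2+\diff s^2),
$$
on a region $0<R<2\epsilon$. This region is a trivial plane bundle over a surface $\Sigma$.

Let $\sigma=\sigma_2+i\sigma_3$ be a unitary coframe on $\Sigma$, oriented so that $\diff\rho\wedge\diff\theta\wedge\sigma_2\wedge\sigma_3>0$. Let $\kappa$ be its connection form, so that $\diff\sigma=-i\kappa\wedge\sigma$ and $\diff\kappa=-K_\Sigma\,\sigma_2\wedge\sigma_3$, where $K_\Sigma$ is the Gauss curvature. Applying \eqref{gauss} to the level sets of $\rho$ gives
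\begin{equation}\label{ansatz}
A_1=\kappa+\cosh\rho\;\vartheta,\qquad A_2+iA_3=\sinh\rho\;\sigma,
\end{equation}
with $\vartheta=\diff\theta$.

Now \eqref{ansatz} makes sense on any oriented Euclidean plane bundle over any oriented Riemannian surface, if $\rho$ is the radial coordinate and $\vartheta$ is a connection form. It extends smoothly over the zero section. Indeed, if locally $\vartheta=\diff\theta+\alpha$, a gauge rotation through $\theta$ turns it into
$$
A_1=\kappa+\cosh\rho\;\alpha+(\cosh\rho-1)\diff\theta,\qquad A_2+iA_3=\sinh\rho\,e^{i\theta}\sigma.
$$
Write $\diff\vartheta=b\,\sigma_2\wedge\sigma_3$. The curvature of \eqref{ansatz} is
\begin{align*}
F_1&=\sinh\rho\,\diff\rho\wedge\vartheta+(\sinh^2\!\rho+b\cosh\rho-K_\Sigma)\,\sigma_2\wedge\sigma_3,\\
F_2+iF_3&=\cosh\rho\,(\diff\rho+i\sinh\rho\;\vartheta)\wedge\sigma.
\end{align*}
The products $F_i\wedge F_j$ vanish for $i\neq j$. It follows that the connection is definite, including on the zero section, whenever $b\geq0$ and $b>K_\Sigma$.

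Replace the part $R<\epsilon/2$ of $\Sigma$ by a disc and extend the metric over it in any way. Choose $b\geq0$ with $b>K_\Sigma$ everywhere, with $b=0$ for $R\geq\epsilon$, and with $\int b\,\sigma_2\wedge\sigma_3\in2\pi\Z$. This is possible because $K_\Sigma=-1$ for $R\geq\epsilon/2$. The integrality means that the trivial plane bundle with connection over $R\geq\epsilon$ extends over the new surface with curvature $b\,\sigma_2\wedge\sigma_3$. Its total space attaches a two-handle along $K$, and \eqref{ansatz} extends the connection over the handle.

It remains to check the boundary behaviour. In terms of the defining function $r'=1/\cosh\rho$, the connection \eqref{ansatz} has a pole. Where $R\geq\epsilon$ we have $r=Rr'$ and $|z|=R(1-r'^2)^{1/2}$. So the old and new coordinates, and the frames adapted to them, are related smoothly up to the boundary.
\end{proof}

If $K$ is the circle $S^1\times\{\pt\}$ in a summand $S^1\times S^2$ of $\del M$, then the surgery removes that summand, whatever the framing.

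\subsection{The divisor at infinity}\label{divisor}

Suppose now that $M$ is admissible and has a boundary component $Y$ which is $S^3$ or $\RP^3$. Put $m=1$ in the first case and $m=2$ in the second. Apply Lemma \ref{standard} with the round metric and put $t=1/r$. Over the end, $Z$ is the product of the unit tangent bundle of $Y$ with a half-line, and
\begin{equation}\label{end}
\omega=\omega_\Gamma+\diff(t\lambda).
\end{equation}
Here $\lambda=\langle e_h,u\rangle$ is the usual contact form and $\omega_\Gamma$ is the two-form associated to $\Gamma_h$.

The generator of the geodesic flow is the Reeb field of $\lambda$. It also lies in the kernel of $\omega_\Gamma$, since it is the horizontal lift of $u$ and $\langle F_\Gamma,u\rangle=-*u$ for the round metric. So $t$ is a Hamiltonian for the geodesic flow, which is a free circle action.

Take the symplectic cut \cite{lerman} at a large level $t=t_1$. That is, discard $t>t_1$ and collapse the orbits in $t=t_1$. This gives a symplectic manifold $X$ containing the space $D$ of oriented great circles as a symplectic divisor. The complement $X\setminus D$ is diffeomorphic to $Z$.

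The space $D$ is the quadric $\P^1\times\P^1$. The unit tangent bundle of $Y$ is the circle bundle of $\mathcal O(m,m)$ over it, and $\diff\lambda$ descends to a K\"ahler form. The reduced form $\omega_\Gamma+t_1\diff\lambda$ is $SO(4)$-invariant, so it is a combination of the two area forms, and it is K\"ahler for large $t_1$. The normal bundle of $D$ is $\mathcal O(m,m)$. By the symplectic neighbourhood theorem, we can fix a tame almost complex structure $J$ on $X$ for which a neighbourhood of $D$ is biholomorphic to a neighbourhood of the zero section in $\mathcal O(m,m)$.

Let $\ell_1,\ell_2\in H_2(X;\Z)$ be the classes of the two rulings of $D$, and let $L$ be the class of a twistor line. We also write $D$ for the Poincar\'e dual of the divisor.

\begin{lemma}\label{topology}
The manifold $X$ has the following properties.
\begin{enumerate}
\item $L=\pm(\ell_1-\ell_2)$.
\item Some class in $H^2(X;\Z)$ has degree one on $L$.
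\item $c_1(X)=3D$ if $m=1$, and $c_1(X)=2D$ if $m=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The class $L$ is represented in $D$ by the sphere of great circles through a point. This sphere projects diffeomorphically to each factor of $\P^1\times\P^1$, so $L=\pm\ell_1\pm\ell_2$. Since $D\cdot L=0$ and $D\cdot\ell_i=m$, the signs are opposite.

Because $H^1(D;\Z)=0$, the Gysin sequence shows that every integral class of degree two on the circle bundle over $D$ is pulled back from $D$. By Mayer--Vietoris, the class in (Z2) extends from $Z$ to $X$.

By adjunction, $c_1(X)\cdot\ell_i=2+m$. Hence $c_1(X)\cdot L=0$, and (Z1) gives $c_1(Z)=0$. So $c_1(X)$ is a multiple of $D$. Evaluating on $\ell_1$ determines the multiple.
\end{proof}

\section{From the divisor to the topology of the filling}\label{curves}

\subsection{Lines at infinity}

A non-constant $J$-holomorphic sphere which is not contained in $D$ meets it positively at each point of intersection. One which is contained in $D$ has class $i\ell_1+j\ell_2$ with $i,j\geq0$, and so has intersection number $m(i+j)>0$ with $D$. It follows that a non-constant stable map of class $\beta$ which meets $D$ has $D\cdot\beta>0$. When $X$ is closed, (Q4) therefore gives
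\begin{equation}\label{vanish}
\langle D,e_1,e_2\rangle_\beta=0\qquad\text{if }\beta\neq0\text{ and }D\cdot\beta\leq0.
\end{equation}

\begin{lemma}\label{lines}
Let $C_1,\dots,C_m\subset D$ be distinct lines of class $\ell_1$, and let $x\in D$ lie on none of them.
\begin{enumerate}
\item The only stable map of genus zero with $D\cdot\beta\leq m$ which meets $C_1,\dots,C_m$ and $x$ is the line of class $\ell_2$ through $x$. It is cut out transversally.
\item If $m=2$, no stable map of genus zero with $D\cdot\beta=1$ meets both $C_1$ and $C_2$.
\end{enumerate}
The same holds with the two rulings exchanged.
\end{lemma}

\begin{proof}
In the first part, the curve meets $D$ in at least $m+1$ distinct points. As $D\cdot\beta\leq m$, some non-constant component lies in $D$. That component must be a line, and all the other non-constant components must be disjoint from $D$. The curve is connected, so there are no others. A line through $x$ which meets $C_1$ has class $\ell_2$.

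The normal bundle $N$ of this line is an extension $0\to\mathcal O\to N\to\mathcal O(m)\to0$. So $H^1(N)=0$ and $h^0(N)=m+2$, which is the number of complex constraints. Suppose that a section of $N$ satisfies the linearised constraints. Its image in $\mathcal O(m)$ has $m+1$ zeros, and so vanishes. It is then a section of $\mathcal O$ which vanishes at $x$, and so is zero. This proves transversality.

In the second part, no non-constant component can lie in $D$, so the curve meets $D$ only once. But $C_1$ and $C_2$ are disjoint.
\end{proof}

The first use of this is to show that $X$ is closed. The argument is modelled on McDuff's proof that a filling of the contact sphere has connected boundary \cite{mcduff}.

\begin{proposition}\label{connected}
Let $M$ be connected and admissible. Suppose that a component $Y$ of $\del M$ is $\#^k(S^1\times S^2)$ or $\RP^3\,\#^k(S^1\times S^2)$, with $k\geq0$. Then $\del M=Y$ and $\pi_1(Y)\to\pi_1(M)$ is onto.
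\end{proposition}

\begin{proof}
Use Lemma \ref{standard} to put $\omega$ in the form \eqref{end} on every end of $Z$. On each end, choose a dilation-invariant almost complex structure compatible with $\diff(t\lambda)$. The associated metric is a Riemannian cone, and in this metric $\omega_\Gamma$ has norm $O(1/t)$. Thus $Z$ is \emph{geometrically bounded}: it has a complete metric with bounded curvature and positive injectivity radius, in which $\omega$ is bounded and uniformly tames an almost complex structure. The same is then true of any cover of $Z$.

Let $\widehat M\to M$ be the cover corresponding to the image of $\pi_1(Y)$. One of its boundary components maps diffeomorphically to $Y$. At this component only, apply Lemma \ref{handle} $k$ times and then make the cut of \S\ref{divisor}. All of these changes take place in a collar of that component. The result is a connected, geometrically bounded symplectic manifold $X$ containing $D$, and we may take $J$ to be the lifted structure outside a compact set. We claim that $X$ is compact.

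By the monotonicity lemma \cite{sikorav}, connected holomorphic curves of area $\omega(\ell_2)$ which meet $C_1$ stay in a fixed compact set. This holds uniformly under small perturbations of $J$ and $C_1$. So the construction of Gromov--Witten pseudocycles \cite[\S6.6]{ms} applies to them unchanged.

After a small generic perturbation, consider the simple spheres of class $\ell_2$ with $m+1$ marked points, of which the first $m$ lie on $C_1,\dots,C_m$. Evaluation at the last point is a six-dimensional pseudocycle in $X$ with relatively compact image. Its degree, which is the signed number of preimages of a generic point, is constant on $X$. By Lemma \ref{lines}, the degree is $1$ near $x$. If $X$ were non-compact, the degree would be $0$. This proves the claim.

It follows that $\widehat M$ is compact and has no other boundary component. So the cover has one sheet, and $\del M=Y$.
\end{proof}

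For the rest of this section, $M$ is connected and admissible with $\del M$ equal to $S^3$ or $\RP^3$. Then $X$ is closed and \S\ref{GW} applies. Let $a_1,a_2\in H^4(X;\Q)$ be the Poincar\'e duals of $\ell_1,\ell_2$. By Lemma \ref{topology}, $\ell_1\neq\ell_2$ in $\mathcal H$.

The boundary of $M$ is a rational homology sphere, so the intersection form of $M$ is non-degenerate over $\Q$. If $b_2(M)>0$, we can therefore choose a compactly supported rational class of degree two on the interior of $M$ whose square is a non-zero multiple $c$ of the orientation class. Pull it back to $X\setminus D$ and extend by zero. The resulting class $\gamma\in H^2(X;\Q)$ satisfies
\begin{equation}\label{gamma}
\gamma\cup D=0,\qquad\gamma\cdot\ell_i=0,\qquad\gamma\cup\gamma=\pm c\,(a_1-a_2)\neq0,\qquad\gamma\cup\gamma\cup\gamma=0.
\end{equation}
The third identity holds because the orientation class pulls back to the Poincar\'e dual of $L$.

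\subsection{The three-sphere}

\begin{proposition}\label{sphere}
If $M$ is connected and admissible with $\del M=S^3$, then $M$ is contractible.
\end{proposition}

\begin{proof}
Here $c_1(X)=3D$. By (Q1) and \eqref{vanish}, the only quantum terms in $D*a_1$ come from the invariants $\langle D,a_1,\pt\rangle_\beta$ with $D\cdot\beta=1$. By (Q3), these equal $\langle a_1,\pt\rangle_\beta$, which is computed by Lemma \ref{lines} and (Q4). The same applies to $a_2$, and we obtain
$$
D*a_1=\pt+q^{\ell_2},\qquad D*a_2=\pt+q^{\ell_1}.
$$
So $D*(a_1-a_2)=q^{\ell_2}-q^{\ell_1}$. This is a non-zero element of the field $\Lambda$, and hence $D$ is invertible for the quantum product.

Suppose that $b_2(M)>0$, and take $\gamma$ as in \eqref{gamma}. A quantum term in $D*\gamma$ would need $D\cdot\beta\geq1$, and so, by (Q1), a third insertion of degree at least $8$. Thus $D*\gamma=D\cup\gamma=0$. This contradicts the invertibility of $D$.

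So $b_2(M)=0$. By Proposition \ref{connected}, $M$ is simply connected. As its boundary is a sphere, duality shows that $H_2(M;\Z)$ is free and $H_3(M;\Z)=0$. Hence $M$ is contractible.
\end{proof}

The mechanism here, in which two curves that would otherwise cancel are given different weights, is the one which makes twisted symplectic cohomology vanish in the work of Ritter \cite{ritter}.

\subsection{Real projective space}

When $m=2$ there can be curves with $D\cdot\beta=1$, and their number depends on the filling. We treat this number as an unknown and show that no value for it is consistent with \eqref{gamma}. The discriminant $\Delta$ which appears below is familiar from the mirror of the canonical bundle of $\P^1\times\P^1$ and its relation to $\RP^3$ \cite{akmv}, but we use nothing from mirror symmetry.

By parts (1) and (2) of Lemma \ref{topology}, the classes $\ell_1$ and $\ell_2$ are not both divisible by two in $\mathcal H$. Label them so that $\ell_2\notin2\mathcal H$. Put
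$$
p=q^{\ell_2},\qquad p'=q^{\ell_1},\qquad w=\sum_{D\cdot\beta=1}\langle\pt\rangle_\beta\,q^\beta.
$$
For $\eta\in H^2(X;\Q)$ and $f=\sum c_\beta q^\beta\in\Lambda$, write $f_\eta=\sum(\eta\cdot\beta)c_\beta q^\beta$. The map $f\mapsto f_\eta$ is a derivation, and $|f_\eta|\leq|f|$.

\begin{lemma}\label{relations}
Suppose that $m=2$. For every $\eta\in H^2(X;\Q)$,
\begin{gather}
a_1*a_1=p,\qquad a_2*a_2=p',\label{squares}\\
D*\eta=w_\eta+(\eta\cdot\ell_2)a_1+(\eta\cdot\ell_1)a_2.\label{Deta}
\end{gather}
If $\eta\cdot\ell_1=0$, then $(a_1*a_2,\eta)=w_\eta$.
\end{lemma}

\begin{proof}
Here $c_1(X)=2D$. By (Q1), the only terms in $a_1*a_1$ come from $\langle a_1,a_1,\eta\rangle_\beta$ with $D\cdot\beta=1$ and from $\langle a_1,a_1,\pt\rangle_\beta$ with $D\cdot\beta=2$. By Lemma \ref{lines} and (Q4), the former vanish and the latter contribute $q^{\ell_2}$. The product $a_2*a_2$ is computed in the same way.

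The cup product $D\cup\eta$ is the push-forward of $\eta|_D$, which is $(\eta\cdot\ell_2)a_1+(\eta\cdot\ell_1)a_2$. By (Q1) and \eqref{vanish}, the quantum terms in $D*\eta$ come from $\langle D,\eta,\pt\rangle_\beta$ with $D\cdot\beta=1$. By (Q3), they add up to $w_\eta$. This proves \eqref{Deta}. In particular,
\begin{equation}\label{DD}
D*D=w+2a_1+2a_2.
\end{equation}

Finally, associativity gives $(D*D*a_1,\eta)=((D*\eta)*a_1,D)$. Suppose that $\eta\cdot\ell_1=0$. By \eqref{DD} and \eqref{squares}, the left side is $2(a_1*a_2,\eta)$. By \eqref{Deta} and \eqref{squares}, the right side is $2w_\eta$.
\end{proof}

\begin{proposition}\label{projective}
No connected admissible manifold has boundary $\RP^3$.
\end{proposition}

\begin{proof}
Suppose that $M$ is one. If $b_2(M)$ were zero, duality and the exact sequence of the pair would make the order of $H_1(\del M;\Z)$ a square. So $b_2(M)>0$ and there is a class $\gamma$ as in \eqref{gamma}.

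The classes $\ell_1,\ell_2$ are linearly independent in $H_2(X;\Q)$, since they are distinct and have the same non-zero intersection number with $D$. Choose $\eta\in H^2(X;\Q)$ with $\eta\cdot\ell_1=0$ and $\eta\cdot\ell_2=1$. By \eqref{gamma}, the constant term of $(\gamma*\gamma,\eta)$ is non-zero and the constant term of $(\gamma*\gamma,\gamma)$ is zero. All the other terms have positive area, so
\begin{equation}\label{sizes}
|(\gamma*\gamma,\eta)|=1,\qquad|(\gamma*\gamma,\gamma)|<1.
\end{equation}

We now compute these two series in another way. By \eqref{Deta}, $D*\gamma=w_\gamma$. Squaring and using \eqref{DD} gives
\begin{equation}\label{key}
\gamma*\gamma*(w+2a_1+2a_2)=w_\gamma^2.
\end{equation}
Put
$$
T=w^2+4p-4p',\qquad\Delta=T^2-16w^2p.
$$
By \eqref{squares}, $(w+2a_1+2a_2)*(w+2a_1-2a_2)=T+4wa_1$ and $(T+4wa_1)*(T-4wa_1)=\Delta$. Multiplying \eqref{key} by $(w+2a_1-2a_2)*(T-4wa_1)$ therefore gives
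$$
\Delta\,\gamma*\gamma=w_\gamma^2\Big(wT-8wp+(2T-4w^2)a_1-2Ta_2+8w\,a_1*a_2\Big).
$$
Pair this with $\gamma$ and with $\eta$, using the last part of Lemma \ref{relations}. Since $T_\eta=2ww_\eta+4p$, the results are
\begin{align}
\Delta\,(\gamma*\gamma,\gamma)&=8w\,w_\gamma^3,\label{Cgamma}\\
\Delta\,(\gamma*\gamma,\eta)&=w_\gamma^2\,(4T_\eta-2T-16p).\label{Ceta}
\end{align}

The series $T$ and $w$ are not both zero, because $p\neq p'$. If both are non-zero, then the leading exponents of $T^2$ and $w^2p$ differ, because $\ell_2\notin2\mathcal H$. In every case,
\begin{equation}\label{Delta}
|\Delta|=\max\big(|T|^2,\,|w|^2|p|\big)>0.
\end{equation}
Now \eqref{sizes} and \eqref{Ceta} imply that
\begin{equation}\label{bound}
|\Delta|\leq|w_\gamma|^2\max\big(|T|,|p|\big).
\end{equation}
In particular $w_\gamma\neq0$. There are two cases.

Suppose first that $|w_\gamma|<|w|$. Since $T_\gamma=2ww_\gamma$, we have $|w_\gamma|^2<|T_\gamma|\leq|T|$. So $|w_\gamma|^2|T|<|T|^2$ and $|w_\gamma|^2|p|<|w|^2|p|$. This contradicts \eqref{Delta} and \eqref{bound}.

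Suppose instead that $|w_\gamma|=|w|$. The leading exponent $\beta$ of $w$ then has $\gamma\cdot\beta\neq0$, so $2\beta$ is neither $\ell_1$ nor $\ell_2$. The numbers $|w|^2$, $|p|$ and $|p'|$ are therefore distinct, and $|T|$ is the largest of them. By \eqref{Delta}, $|\Delta|=|T|^2$. The inequality \eqref{bound} now reads $|T|^2\leq|w|^2|T|$, which forces $|T|=|w|^2$. Then \eqref{Cgamma} gives $|(\gamma*\gamma,\gamma)|=|w|^4/|T|^2=1$. This contradicts \eqref{sizes}.
\end{proof}

\section{Metric consequences}\label{metric}

We can now assemble the results of the last two sections.

\begin{theorem}\label{main}
Let $M$ be a compact, connected, oriented Riemannian four-manifold with two-convex boundary. Suppose that $R_{1212}+R_{1234}<0$ in every oriented orthonormal frame. Let $Y$ be a component of $\del M$.
\begin{enumerate}
\item If $Y\cong S^3$, then $M$ is homeomorphic to $B^4$.
\item If $Y\cong\#^k(S^1\times S^2)$, then $\del M=Y$, the map $\pi_1(Y)\to\pi_1(M)$ is an isomorphism, and $H_2(M;\Z)=H_3(M;\Z)=0$.
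\item $Y$ is not diffeomorphic to $\RP^3\,\#^k(S^1\times S^2)$ for any $k\geq0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $Y$ is one of the manifolds listed. By Lemma \ref{extend}, $M$ is admissible. By Proposition \ref{connected}, $\del M=Y$ and $\pi_1(Y)\to\pi_1(M)$ is onto. Apply Lemma \ref{handle} $k$ times to obtain an admissible manifold $M'\supset M$ whose boundary is $S^3$ or $\RP^3$. Proposition \ref{projective} excludes the second possibility, which proves (3).

In the remaining case, $M'$ is contractible by Proposition \ref{sphere}. When $k=0$, we have $M'=M$, and (1) follows from Freedman's theorem \cite{freedman} that a homotopy four-sphere is homeomorphic to $S^4$.

For general $k$, the homology of the pair $(M',M)$ is $\Z^k$, concentrated in degree two. The exact sequence gives $H_1(M;\Z)\cong\Z^k$ and $H_2(M;\Z)=H_3(M;\Z)=0$. So the surjection $\pi_1(Y)\to\pi_1(M)$ is an isomorphism on first homology, and the second homology of the group $\pi_1(M)$ vanishes. By Stallings' theorem \cite{stallings}, it induces isomorphisms on the quotients by all the terms of the lower central series. The free group $\pi_1(Y)$ is residually nilpotent, so the map is injective.
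\end{proof}

\begin{corollary}\label{PE}
Let $g$ be a conformally compact Einstein metric, with $\Ric=-3g$, on the interior of a compact, connected, oriented four-manifold $M$. Suppose that every eigenvalue of $W^+$ is less than $1$, as happens when $g$ is anti-self-dual. Then conclusions (1)--(3) of Theorem \ref{main} hold.
\end{corollary}

\begin{proof}
The hypothesis on $W^+$ is \eqref{ineq}. The principal curvatures of the level sets of a defining function $r$ tend to $1$ as $r\to0$. So Theorem \ref{main} applies to $\{r\geq\epsilon\}$ for small $\epsilon$, and this region is diffeomorphic to $M$.
\end{proof}

Reversing the orientation shows that any conformally compact Einstein filling of $\RP^3$, and any oriented one of $S^3$ which is not a topological ball, has substantial Weyl curvature of both chiralities: assuming the filling is oriented, each of $W^+$ and $W^-$ has an eigenvalue at least $1$ somewhere. Such fillings exist, for example the Page--Pope metrics on $\mathcal O(-1)$ and $\mathcal O(-2)$ \cite{pp}. The boundary connected sum theorem of Mazzeo--Pacard \cite{mp} then gives conformally compact Einstein fillings of every $\RP^3\,\#^k(S^1\times S^2)$. So the hypothesis on $W^+$ cannot be dropped.

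The inequality in Theorem \ref{main} must also be strict. A large ball in the Eguchi--Hanson space has convex boundary $\RP^3$ and, in the hyperk\"ahler orientation, $R_{1212}+R_{1234}=0$.

Combining Corollary \ref{PE} with the known examples settles the existence question for the circle bundles of non-positive degree over the sphere.

\begin{corollary}
For $n\geq0$, the boundary of the disc bundle of $\mathcal O(-n)\to\P^1$ is the conformal infinity of a conformally compact anti-self-dual Einstein metric if and only if $n\neq2$.
\end{corollary}

\begin{proof}
For $n=0$, take the quotient of hyperbolic space by a dilation. For $n=1$, take hyperbolic space itself. For $n\geq3$, take the metrics on $\mathcal O(-n)$ of \cite{pedersen,cs}. For $n=2$, the boundary is $\RP^3$.
\end{proof}

Two questions are left open by this argument. It does not determine the smooth structure of the ball in Theorem \ref{main}. Nor does it treat the other spherical space forms, for which the cut in \S\ref{divisor} produces an orbifold.

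\end{document}
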